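\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{cnj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{rec}[thm]{Recollection}
\newtheorem{cnstr}[thm]{Construction}
\newtheorem{qst}[thm]{Question}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Ss}{\mathbb{S}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MUb}{\overline{\mathrm{MU}}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}

\title{A quasi-polynomial bound in the nilpotence theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
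Nishida proved that the stable stems of positive degree consist of nilpotent
elements, with a bound on the exponent that grows at least exponentially.
Devinatz--Hopkins--Smith proved that a map from a finite spectrum to the sphere
is smash nilpotent if it vanishes in complex bordism. Their proof gives no value
for the exponent.

We prove both theorems, at every prime $p$, with exponent
$d^{(1+o(1))\log_p d}$, where $d$ is the dimension of the source. We deduce that
the $E_\infty$-page of the Adams--Novikov spectral sequence vanishes above the
curve $n\exp(-c\sqrt{\log n})$. The proof is an induction along a Frobenius
family in the homology of $\Omega^2S^{2n+1}$, in which each step costs one Adams
filtration.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Much of the global structure of stable homotopy theory rests on the fact that
certain maps have a power which vanishes. Very little is known about which power
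this is. The first example is provided by the stable stems.

\begin{thm}[Nishida \cite{Nis}]\label{thm:nishida}
Every element of $\pi_d\Ss$ with $d>0$ is nilpotent.
\end{thm}

\begin{rmk}
For elements of order $p$, Nishida bounds the exponent by a linear function of
$d$. For general elements he uses the Kahn--Priddy theorem and James periodicity,
and the resulting bound grows at least exponentially.
\end{rmk}

Devinatz, Hopkins and Smith showed that this is a special case of a property of
complex bordism.

\begin{thm}[Devinatz--Hopkins--Smith \cite{DHS}]\label{thm:dhs}
Let $F$ be a finite spectrum and let $f\colon F\to\Ss$ be a map whose composite
with the unit of $\MU$ is null. Then $f^{\otimes e}$ is null for some $e$.
\end{thm}

Applying this to the skeleta of the fiber of $\Ss\to\MU$ shows that $e$ can be
bounded in terms of the dimension of $F$ alone. The proof, however, passes
through equalities of Bousfield classes and does not say what the bound is.

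\begin{qst}\label{qst}
Do Theorems~\ref{thm:nishida} and \ref{thm:dhs} hold with an explicit exponent
that is subexponential in the dimension?
\end{qst}

The same gap appears in the Adams--Novikov spectral sequence. Fix a prime $p$ and
let $g(n)$ be the largest Adams--Novikov filtration of a nonzero element in the
$p$-local stable stems of degree at most $n$. The following is a strong form of
Theorem~\ref{thm:dhs}. A proof appears in \cite{Mat}.

\begin{thm}[Hopkins--Smith]
$g(n)=o(n)$.
\end{thm}

\begin{cnj}[Hopkins--Smith, see {\cite[Conjecture 2.2]{Bur}}]\label{cnj}
$g(n)=n^{1/2+o(1)}$.
\end{cnj}

Burklund \cite[Section 2]{Bur} points out that the conjecture would give the
exponent $d^{1+o(1)}$ in Nishida's theorem, and proposes quantitative nilpotence
theorems as a way to approach it. As far as we know, no explicit sublinear bound
on $g$ has been proved, and no subexponential bound in Theorem~\ref{thm:nishida}
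or \ref{thm:dhs} has appeared.

We answer Question~\ref{qst} affirmatively. From now on all spectra are
$p$-local. For $d\ge2$ set
\[
h=\lfloor\log_pd\rfloor,\qquad e(d)=\bigl(18(h+1)^2d\bigr)^h=d^{(1+o(1))\log_pd}.
\]

\begin{thm}\label{thm:main}
Let $F$ be a finite spectrum of dimension at most $d$ and let $f\colon F\to\Ss$
be a map whose composite with the unit of $\MU$ is null. Then $f^{\otimes e(d)}$
is null.
\end{thm}

The bound does not depend on the number of cells of $F$ or on the order of $f$.
The proof does not use Theorem~\ref{thm:nishida} or \ref{thm:dhs}.

\begin{cor}\label{cor:main}
Let $d\ge2$.
\begin{enumerate}
\item If $R$ is a connective ring spectrum and $\alpha\in\pi_dR$ maps to zero in
$\MU_dR$, then $\alpha^{e(d)}=0$. In particular $\alpha^{e(d)}=0$ for every
$\alpha\in\pi_d\Ss$.
\item If $X$ is a connective finite spectrum of dimension at most $d-j$ and
$v\colon\Sigma^jX\to X$ is a map with $\MU\otimes v$ null, then $v^{e(d)}$ is
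null.
\end{enumerate}
\end{cor}

We also obtain an explicit sublinear vanishing curve.

\begin{thm}\label{thm:curve}
For all sufficiently large $n$,
\[
g(n)\le n\cdot p^{-\frac15\sqrt{\log_pn}}.
\]
\end{thm}

\begin{rmk}
These results fall short of Conjecture~\ref{cnj}, which remains open. Our proof
descends from $\MU$ to $\Ss$ in $h$ stages. Each stage multiplies the exponent by
$d^{1+o(1)}$, which is the size the conjecture predicts for the whole exponent.
The loss comes from composing the stages.
\end{rmk}

\subsection*{Induction along a Frobenius family}

Our argument loosely resembles the method by which Burklund and Xu \cite{BX} study the families $h_j^2$
and $h_j^3$. Three features of their work are relevant. The calculation near the
$j$th member of a $\mathrm{Sq}^0$-family is independent of $j$
\cite[Section 6]{BX}. Extended powers lead from $j$ to $j+1$ with control over
the Adams filtration (\cite[Section 7]{BX}, refining \cite{BJM}). The groups
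which could interfere are excluded by counting binary digits
\cite[Section 4]{BX}.

We run an induction in the ring $U=\Sigma^\infty_+\Omega^2S^{2n+1}$,
which is assembled from the extended powers of an odd sphere. Its homology
contains a family $y_0,y_1,\dots$ analogous to the classes $h_j^2$. Modulo the
earlier members, each $y_j$ behaves exactly as $y_0$ does. We use this to show
that passing from $j$ to $j+1$ costs a single Adams filtration, however large the
powers of the earlier members that have intervened. Since $y_j$ has weight
$p^{j+1}$, a digit count ends the induction after logarithmically many steps.
The result is Theorem~\ref{thm:key}, which is the main new ingredient of the
paper.

Several other ingredients are classical. The descent through the spectra $X(n)$
and the action of $U$ on them come from \cite{DHS}. The fact that inverting $y_0$
produces Eilenberg--Mac Lane spectra goes back to \cite{Nis,Mah,Coh}, and is also
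central to \cite{DHS}. Our tower of modules is modeled on the chromatic
resolution \cite{MRW} and the self-maps of \cite{HS}. For a module with a single
cell, a logarithmic bound like that of Theorem~\ref{thm:key} can be read off from
the resolution of Brown and Gitler \cite{BG}. We need a bound for arbitrary
finite modules which is independent of the number of cells.

\subsection{An outline of the paper}

Section~\ref{sec:review} reviews the spectra $X(n)$ and the ring $U$. In
Section~\ref{sec:proof} we reduce Theorem~\ref{thm:main} and
Corollary~\ref{cor:main} to Theorem~\ref{thm:key}. In Section~\ref{sec:large} we
show that certain $U$-modules are Eilenberg--Mac Lane spectra in a range.
Section~\ref{sec:induction} carries out the induction and proves
Theorem~\ref{thm:key}. Theorem~\ref{thm:curve} is proved in
Section~\ref{sec:curve}.

\subsection{Notations and conventions}

\begin{enumerate}
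\item We write $H_*$ for mod $p$ homology and $\A$ for the dual Steenrod algebra.
The conjugates of Milnor's generators are $\zeta_i$ and $\bar\tau_i$, with
$\zeta_0=1$.
\item We write $\dim F\le d$ if $F$ is built from finitely many $p$-local cells
of dimension at most $d$. A spectrum is $c$-connective if its homotopy groups
vanish in degrees below $c$.
\item For a ring spectrum $R$, a map $f\colon F\to\Ss$ is \emph{$R$-null} if its
composite with the unit of $R$ is null. Equivalently, $f\otimes R$ is null.
\item We write $\MUb$ for the fiber of $\Ss\to\MU$. It is $1$-connective.
\end{enumerate}

\section{The spectra $X(n)$ and double loop spaces}\label{sec:review}

\subsection{The spectra $X(n)$}

\begin{rec}\label{rec:X}
The Thom spectrum $X(n)$ of $\Omega SU(n)\to\Omega SU\simeq BU$ is a connective
ring spectrum. We need three facts about it, for which see \cite{DHS} and
\cite[Section 6.5]{Rav86}.
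\begin{enumerate}
\item The cofiber of $X(n)\to\MU$ is $2n$-connective.
\item There are connective ring spectra $T(j)$, with $T(0)=\Ss$, such that for
$p^j\le n<p^{j+1}$ the spectrum $X(n)$ is a sum of $T(j)$ and positive
suspensions of $T(j)$ \cite[Theorem 6.5.1]{Rav86}. In this range a map is
therefore $X(n)$-null if and only if it is $T(j)$-null.
\item Taking Thom spectra fiberwise in the fibration
$\Omega SU(n)\to\Omega SU(n+1)\to\Omega S^{2n+1}$ gives a local system on
$\Omega S^{2n+1}$ with fiber $X(n)$ and colimit $X(n+1)$. Thus $X(n)$ is a right
module over $U=\Sigma^\infty_+\Omega^2S^{2n+1}$, and
\[
X(n)\otimes_U\Ss\simeq X(n+1),
\]
where $U$ acts on $\Ss$ through its augmentation.
\end{enumerate}
\end{rec}

\subsection{The graded ring $U$}

Fix $n\ge1$. A graded spectrum is a family $E=(E_i)_{i\in\mathbb Z}$. We call $i$
the \emph{weight} and write $E(j)$ for the shift of $E$ which raises weights by
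$j$.

\begin{cnstr}
By the approximation theorem \cite{May}, $U$ is the free $\mathbb E_2$-algebra on
$S^{2n-1}$, compatibly with augmentations. We grade it by placing the generator
in weight $1$. Then $U$ is concentrated in weights $\ge0$, each $U_i$ is finite,
and $U_0=\Ss$. A class or cell of weight $i$ and degree $t$ is said to have
\emph{depth} $2ni-t$. Depth is additive under products, and desuspension raises
it by one.

The bar construction $B=\Ss\otimes_U\Ss$ is the free $\mathbb E_1$-algebra on
$S^{2n}(1)$ \cite[Section 5.2.2]{HA}. In each weight $i\ge0$ it is a single
sphere of depth $0$.
\end{cnstr}

\begin{rec}\label{rec:homology}
The ring $\R=H_*U$ and its Steenrod operations are computed in
\cite[Part III]{CLM}. We have
\[
\R=\F_2[x_0,x_1,\dots]\quad(p=2),\qquad
\R=\Lambda(x_0,x_1,\dots)\otimes\F_p[y_0,y_1,\dots]\quad(p\text{ odd}).
\]
At $p=2$ we put $y_j=x_j^2$. At all primes $x_j$ has weight $p^j$ and depth $1$,
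while $y_j$ has weight $p^{j+1}$ and depth $2$. The ring $\R$ is free over
$\F_p[y_0,y_1,\dots]$ on the products of distinct $x_j$.

After rescaling the generators by units, the coaction is given at $p=2$ by
\[
\psi(x_j)=\sum_{i=0}^j\zeta_i\otimes x_{j-i}^{2^i},
\]
and at odd primes by
\[
\psi(y_j)=\sum_{i=0}^j\zeta_i\otimes y_{j-i}^{p^i},\qquad
\psi(x_j)=1\otimes x_j+\sum_{i=0}^{j-1}\bar\tau_i\otimes y_{j-1-i}^{p^i}.
\]
These formulas say that, up to units, the Bockstein sends $x_{j+1}$ to $y_j$,
that for odd $p$ the dual of $P^1$ sends $y_{j+1}$ to $y_j^p$, and that the
remaining indecomposable operations vanish on the generators.
\end{rec}

\subsection{Modules over $U$}

By a \emph{module} we mean a graded left $U$-module. It is \emph{finite} if it is
built from finitely many cells $\Sigma^tU(i)$. Each weight of a finite module is
a finite spectrum. The homology of a module is an $\R$-module with a compatible
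$\A$-coaction. The ring $\R$ is coherent, being a union of Noetherian subrings
over which it is free. Hence the homology of a finite module is a coherent
$\R$-module.

Since $U$ is an $\mathbb E_2$-algebra, modules form a closed monoidal category
\cite[Section 5.1.4]{HA}. In particular the graded spectrum $\Hom(Q,M)$ of module
maps is itself a module. If $Q$ is finite, then $\Hom(Q,M)$ is built from
finitely many shifts of $M$. For $y\in\R$, the class
$y\cdot\mathrm{id}\in H_*\Hom(M,M)$ acts on $H_*M$ as multiplication by $y$.

\begin{lem}\label{lem:tower}
There is a tower of modules $\dots\to P^2\to P^1\to P^0=U$ with the following
properties.
\begin{enumerate}
\item The cofiber of $P^{s+1}\to P^s$ is a graded spectrum $W^s$ on which $U$
acts through the augmentation.
\item For each $s$ and $N$ there is a map $Q\to P^s$, where $Q$ is a finite
module with cells of depth $s$ and weight less than $N$, whose cofiber is built
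from cells of depth $s$ and weight at least $N$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $W^s=\Ss\otimes_UP^s$ and let $P^{s+1}$ be the fiber of the natural map
$P^s\to W^s$. Applying $\Ss\otimes_U-$ to this map gives a section of the
projection $B\otimes W^s\to W^s$. Hence
$W^{s+1}\simeq\Sigma^{-1}\bar B\otimes W^s$, where $\bar B$ is the positive weight
part of $B$. It follows that $W^s$ is a sum of spheres of depth $s$, with
finitely many in each weight.

Suppose that a module $P$ is concentrated in weights $\ge i$. As $U_0=\Ss$, we
have $P_i\simeq(\Ss\otimes_UP)_i$. The cofiber $P'$ of $U\otimes P_i(i)\to P$ is
concentrated in weights $>i$, and $\Ss\otimes_UP'$ is the part of
$\Ss\otimes_UP$ in those weights. Repeating this builds $P^s$ from the modules
$U\otimes W^s_i(i)$ in order of increasing $i$, which gives (2).
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

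This section proves Theorem~\ref{thm:main} using one input, which will be
established in Sections~\ref{sec:large} and \ref{sec:induction}.

\begin{thm}\label{thm:key}
Let $f\colon F\to\Ss$ be zero on mod $p$ homology, with $\dim F\le d$, and let
$k\ge0$. Let $Q$ be a finite module whose cells have weight less than $p^{k+1}$
and depth at least $k(d+1)+3$. Then for every module map $\phi\colon Q\to U$, the
module map
\[
f^{\otimes k}\otimes\phi\colon F^{\otimes k}\otimes Q\to U
\]
is null.
\end{thm}

We first use it to descend from $X(n+1)$ to $X(n)$. The important feature of the
next statement is that $k$ need only be logarithmic in the dimension of $G$.

\begin{prop}\label{prop:step}
Let $f\colon F\to\Ss$ be zero on mod $p$ homology and let $\gamma\colon G\to\Ss$
be $X(n+1)$-null. Suppose that $\dim F\le d$ and $\dim G\le D$, where $d,D\ge0$.
Let $k\ge0$ and $s=k(d+1)+3$. If $s(D+1)<p^{k+1}$, then
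$f^{\otimes k}\otimes\gamma^{\otimes s}$ is $X(n)$-null.
\end{prop}

\begin{proof}
We forget the gradings and apply $X(n)\otimes_U-$ to the tower of
Lemma~\ref{lem:tower}. By Recollection~\ref{rec:X}(3), the cofiber $C$ of
$X(n)\otimes_UP^s\to X(n)$ has a filtration with quotients $X(n+1)\otimes W^j$
for $0\le j<s$. The map $\gamma$ becomes null after tensoring with any of these
quotients, so $\gamma^{\otimes s}\otimes C$ is null. The composite
$G^{\otimes s}\to\Ss\to X(n)$ therefore lifts to $X(n)\otimes_UP^s$.

Take $Q\to P^s$ as in Lemma~\ref{lem:tower}(2), with $N=p^{k+1}$. Since $X(n)$ is
connective, the cofiber of $X(n)\otimes_UQ\to X(n)\otimes_UP^s$ is
$(2np^{k+1}-s)$-connective. Our hypothesis gives $2np^{k+1}-s>sD$, and
$\dim G^{\otimes s}\le sD$. So we can lift further, to a map
$\ell\colon G^{\otimes s}\to X(n)\otimes_UQ$.

Let $\phi$ be the composite $Q\to P^s\to U$. Then
$f^{\otimes k}\otimes\gamma^{\otimes s}$, followed by the unit of $X(n)$, is the
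composite
\[
F^{\otimes k}\otimes G^{\otimes s}\xrightarrow{1\otimes\ell}
X(n)\otimes_U(F^{\otimes k}\otimes Q)
\xrightarrow{1\otimes(f^{\otimes k}\otimes\phi)}X(n).
\]
The second map is null by Theorem~\ref{thm:key}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put
\[
k=6(h+1)^2,\qquad s=k(d+1)+3,\qquad b=3kd,
\]
so that $e(d)=b^h$. Since $d\ge2$, we have $s+k\le b$. Since $d<p^{h+1}$ and
$\log_2(18u^2)\le5u$ for all integers $u\ge1$, we have $\log_pb<6(h+1)$. Hence
\begin{equation}\label{eq:size}
b^{h+1}<p^k.
\end{equation}

We prove by downward induction on $j$ that $f^{\otimes b^{h-j}}$ is $T(j)$-null
for $0\le j\le h$. The case $j=0$ is the theorem.

For $j=h$, put $m=p^{h+1}-1$, so that $m\ge d$. The fiber of $X(m)\to\MU$ is
$(2m-1)$-connective and $d\le2m-2$. Thus $f$ is $X(m)$-null, and so it is
$T(h)$-null.

Now let $j<h$ and suppose that $\gamma=f^{\otimes b^{h-j-1}}$ is $T(j+1)$-null.
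Put $n=p^{j+1}-1$, so that $\gamma$ is $X(n+1)$-null. The source of $\gamma$ has
dimension at most $D=b^{h-1}d$, and by \eqref{eq:size}
\[
s(D+1)\le2b^hd\le b^{h+1}<p^{k+1}.
\]
The map $f$ is zero on mod $p$ homology because it is $\MU$-null.
Proposition~\ref{prop:step} shows that $f^{\otimes(k+sb^{h-j-1})}$ is
$X(n)$-null, hence $T(j)$-null. As $k+sb^{h-j-1}\le b^{h-j}$, this completes the
induction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $F$ be a finite $d$-skeleton of $\MUb$, let $f\colon F\to\Ss$ be the natural
map, and put $e=e(d)$. Then $\MUb/F$ is $(d+1)$-connective, and $f^{\otimes e}$
is null by Theorem~\ref{thm:main}.

In (1), the class $\alpha$ lifts to $\MUb\otimes R$ and hence, by connectivity,
to $F\otimes R$. So $\alpha^e$ factors through
$f^{\otimes e}\otimes R^{\otimes e}$. This applies to all of $\pi_d\Ss$, because
that group is finite and $\MU_d$ is torsion free. In (2), the map $v$ lifts to
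$F\otimes X$ for the same reason, so $v^e$ factors through
$f^{\otimes e}\otimes X$.
\end{proof}

\section{Modules in large weight}\label{sec:large}

The aim of this section is Proposition~\ref{prop:range}, which has the same form
for every member of the family $y_k$. We say that an $\R$-module has
\emph{type at least $k$} if each of $y_0,\dots,y_{k-1}$ acts nilpotently on it.
We apply the same term to a $U$-module if its homology has this property. The
property is preserved by shifts and cofibers.

We begin with the digit count.

\begin{lem}\label{lem:digits}
Let $\mu$ be a product of distinct classes $x_j$ and of powers of the classes
$y_j$ with $j\ge k$. If $\mu$ has weight $w$, then its depth is at most
$k+1+2w/p^{k+1}$.
\end{lem}

\begin{proof}
The factors among $x_0,\dots,x_k$ contribute at most $k+1$. Every other factor
has weight at least $p^{k+1}$ and depth at most $2$.
\end{proof}

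Recall that an $\A$-comodule is \emph{extended} if it is isomorphic to
$\A\otimes W$ for a graded vector space $W$. Extended comodules are injective.

\begin{lem}\label{lem:extended}
Let $H$ be a graded $\R$-module of type at least $k$ with a compatible
$\A$-coaction. For large $a$, multiplication by $y_k^{p^a}$ is a comodule map.
With the resulting coaction, each weight of $y_k^{-1}H$ is an extended comodule.
\end{lem}

\begin{proof}
By Recollection~\ref{rec:homology}, the difference
$\psi(y_k^{p^a})-1\otimes y_k^{p^a}$ lies in
$\A\otimes(y_0^{p^a},\dots,y_{k-1}^{p^a})$. This gives the first claim.

Let $\mathfrak p$ be the ideal $(x_0,\dots,x_{k-1})$ if $p=2$, and the ideal
$(x_0,\dots,x_k,y_0,\dots,y_{k-1})$ if $p$ is odd. It is a subcomodule of $\R$,
some power of it annihilates $H$, and $y_k$ is primitive modulo $\mathfrak p$.
Define an algebra map from $\A$ to the weight zero part of
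$y_k^{-1}\R/\mathfrak p$ by
\[
\zeta_j\mapsto\frac{x_{k+j}}{x_k^{2^j}}\quad(p=2),\qquad
\zeta_j\mapsto\frac{y_{k+j}}{y_k^{p^j}},\quad
\bar\tau_j\mapsto\frac{x_{k+j+1}}{y_k^{p^j}}\quad(p\text{ odd}).
\]
It is a comodule map, as one sees by comparing Recollection~\ref{rec:homology}
with the formulas
\[
\Delta\zeta_j=\sum_{i=0}^j\zeta_i\otimes\zeta_{j-i}^{p^i},\qquad
\Delta\bar\tau_j=1\otimes\bar\tau_j+\sum_{i=0}^j\bar\tau_i\otimes\zeta_{j-i}^{p^i}.
\]

The powers of $\mathfrak p$ give a finite filtration of $y_k^{-1}H$ by
subcomodules. Its quotients are modules over $y_k^{-1}\R/\mathfrak p$ with
compatible coaction. Each weight of each quotient is therefore a Hopf module over
$\A$, and is extended by the fundamental theorem of Hopf modules. Since extended
comodules are injective, the filtration splits.
\end{proof}

\begin{prop}\label{prop:range}
Let $E$ be a finite module of type at least $k$ and let $c\ge0$. For $N\ge1$, let
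$w_N=Np^{k+1}$ and $t_N=2nw_N-2N$ be the weight and degree of $y_k^N$. The
following hold for all sufficiently large $N$.
\begin{enumerate}
\item Every primitive in $H_{t_N}(E_{w_N})$ is in the Hurewicz image.
\item If $\dim G\le t_N+c$, then any map $G\to E_{w_N}$ which is zero on mod $p$
homology is null.
\end{enumerate}
\end{prop}

\begin{proof}
Put $H=H_*E$. By coherence, the kernel and cokernel of $y_k$ on $H$ are finitely
generated. Both have type at least $k+1$, so both are quotients of finite sums of
shifts of $\R/(y_0^a,\dots,y_k^a)$ for some $a$. By Lemma~\ref{lem:digits},
applied with $k+1$, there is a constant $C$ such that in each weight $w$ they are
concentrated in depths at most $C+2w/p^{k+2}$. In weight $w_m$ this bound is
$C+2m/p$.

For large $N$ we have $2m-c-1>C+2m/p$ whenever $m\ge N$. For such $m$,
multiplication by $y_k$ is therefore a bijection from weight $w_m$ and depth
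$\delta$ to weight $w_{m+1}$ and depth $\delta+2$, provided that
$\delta\ge2m-c-1$. It follows that the comodule map
\[
H_*(E_{w_N})\longrightarrow(y_k^{-1}H)_{w_N}
\]
is an isomorphism in degrees at most $t=t_N+c+1$. Its target is extended by
Lemma~\ref{lem:extended}.

Let $W$ be the space of primitives of $H_*(E_{w_N})$ in degrees at most $t$, and
let $HW$ be the generalized Eilenberg--Mac Lane spectrum with homotopy groups
$W$. A linear retraction $H_*(E_{w_N})\to W$ determines a map
$\rho\colon E_{w_N}\to HW$. In degrees at most $t$, the comodule map
$H_*\rho\colon H_*(E_{w_N})\to\A\otimes W$ is injective on primitives, hence
injective. By the previous paragraph its source and target have the same finite
dimension in each of these degrees, so it is bijective there.

Both spectra are bounded below and of finite type, so the cofiber of $\rho$ is
$(t+1)$-connective. Thus $[G,E_{w_N}]\to[G,HW]$ is bijective when
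$\dim G\le t-1$. Both claims now follow from the corresponding facts for $HW$.
\end{proof}

\section{The induction on $k$}\label{sec:induction}

We can now pass from one member of the family to the next. For a module $M$,
write $y_k^{-N}M$ for the shift $\Sigma^{-t_N}M(-w_N)$, with $t_N$ and $w_N$ as
in Proposition~\ref{prop:range}. The shift lowers weights by $Np^{k+1}$ and
depths by $2N$.

\begin{prop}\label{prop:inductive}
Let $M$ be a finite module of type at least $k$, let $Q$ be a finite module, and
let $\phi\colon Q\to M$ be a module map. Let $F$ be a finite spectrum and let
$f\colon F\to\Ss$ be zero on mod $p$ homology. Then for some $N\ge1$ there is a
module map
\[
v\colon M\to y_k^{-N}M
\]
which induces multiplication by $y_k^N$ on homology, and for which
$v\circ(f\otimes\phi)$ is null.
\end{prop}

\begin{proof}
The modules $E=\Hom(M,M)$ and $E'=\Hom(Q,M)$ are built from finitely many shifts
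of $M$. They are therefore finite and of type at least $k$. Choose $c\ge0$ with
$\dim F\le c$, and choose $a$ as in Lemma~\ref{lem:extended} for $H_*E$. Let $N$
be a multiple of $p^a$ which is large enough for Proposition~\ref{prop:range} to
apply to both $E$ and $E'$.

The class $\mathrm{id}\in H_0(E_0)$ is primitive, so $y_k^N\cdot\mathrm{id}$ is
primitive too. By Proposition~\ref{prop:range}(1) it is the Hurewicz image of
some $v\in\pi_{t_N}E_{w_N}$. This is a module map $M\to y_k^{-N}M$ with the
required effect on homology.

The map $v\circ(f\otimes\phi)$ is adjoint to the composite
\[
\Sigma^{t_N}F\xrightarrow{\ f\ }S^{t_N}\xrightarrow{\ v\circ\phi\ }E'_{w_N}.
\]
This composite is zero on mod $p$ homology, so it is null by
Proposition~\ref{prop:range}(2).
\end{proof}

We have no control over $N$ in this proposition. None is needed, because the
estimate which ends the induction does not involve it.

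\begin{proof}[Proof of Theorem~\ref{thm:key}]
We construct finite modules and module maps
\[
M^k\to\dots\to M^1\to M^0=U,\qquad\phi_j\colon F^{\otimes j}\otimes Q\to M^j,
\]
such that $\phi_j$ lifts $f^{\otimes j}\otimes\phi$ and $H_*M^j$ is a shift of
$\R/(y_0^{N_0},\dots,y_{j-1}^{N_{j-1}})$ for some positive integers $N_i$.

Start with $\phi_0=\phi$. Suppose that $\phi_j$ has been constructed. Then $M^j$
has type at least $j$, and Proposition~\ref{prop:inductive} provides a map
$v\colon M^j\to y_j^{-N_j}M^j$ which kills $f\otimes\phi_j$. Let $M^{j+1}$ be its
fiber and let $\phi_{j+1}$ be a lift of $f\otimes\phi_j$. Multiplication by
$y_j^{N_j}$ is injective on $H_*M^j$, so $H_*M^{j+1}$ is the desuspension of the
cokernel of $H_*v$. This has the required form.

Keeping track of the shifts, $H_*M^k$ has a basis consisting of the $k$-fold
desuspensions of the fractions
\[
\frac{\mu}{y_0^{a_0}\cdots y_{k-1}^{a_{k-1}}},\qquad1\le a_j\le N_j,
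\]
where $\mu$ is a monomial as in Lemma~\ref{lem:digits}. Consider such a class of
weight $w<p^{k+1}$, and put $a=a_0+\dots+a_{k-1}$, so that $a\ge k$. The weight
of $\mu$ is at most $w+ap^k$. By Lemma~\ref{lem:digits}, the depth of the class
is at most
\[
k-2a+\Bigl(k+1+\frac{2w}{p^{k+1}}+\frac{2a}{p}\Bigr)<2k+3-a\le k+3.
\]
So for $w<p^{k+1}$ the finite spectrum $M^k_w$ has no homology in depths
$\ge k+3$. By the Hurewicz theorem it has no homotopy in these depths either.

The cells of $F^{\otimes k}\otimes Q$ have weight less than $p^{k+1}$ and depth
at least $k(d+1)+3-kd=k+3$. Hence every module map
$F^{\otimes k}\otimes Q\to M^k$ is null. In particular $\phi_k$ is null, and so
is $f^{\otimes k}\otimes\phi$.
\end{proof}

\section{The Adams--Novikov vanishing curve}\label{sec:curve}

To prove Theorem~\ref{thm:curve} we apply Theorem~\ref{thm:main} to a finite
complex whose $E_2$-page has a vanishing line of small slope. This is the
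strategy of Hopkins and Smith (see \cite{Mat}), and we only have to keep track of
sizes. In this section $n$ denotes a stem.

Let $\mathfrak m=(p,v_1,v_2,\dots)\subset\BP_*$ and
$\PP=\BP_*\BP/\mathfrak m=\F_p[t_1,t_2,\dots]$. For $r\ge1$ consider the quotient
Hopf algebra
\[
\PP_r=\PP/(t_1^{p^r},t_2^{p^{r-1}},\dots,t_r^p,t_{r+1},t_{r+2},\dots).
\]
The map $\PP\to\PP_r$ is an isomorphism in degrees below $(2p-2)p^r$. The next
lemma is a variant of a construction of J.~Smith \cite[Appendix C]{Rav92}.

\begin{lem}\label{lem:Y}
There is a nonzero finite spectrum $Y$, with cells in even dimensions between $0$
and $p^{4r}-1$, such that $\BP_*Y/\mathfrak m$ is an injective $\PP_r$-comodule.
\end{lem}

\begin{proof}
Let $V=\BP_*(\mathbb{CP}^{p^r})/\mathfrak m$, of dimension $m=p^r+1$. The matrix
coefficients of its coaction generate $\PP_r$. The coaction therefore embeds the
unipotent group scheme $\operatorname{Spec}\PP_r$ in the $r$th Frobenius kernel
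of $SL(V)$.

Let $\mathrm{St}$ be the simple $GL(V)$-module with highest weight
$\lambda=(p^r-1)(m-1,\dots,1,0)$. This Steinberg module is tilting, and it is
injective over the $r$th Frobenius kernel \cite[II.3.19 and II.10.2]{Jan}. So it
is injective over $\PP_r$. The indecomposable tilting module whose highest weight
is a $p$-regular partition of $K$ is a summand of $V^{\otimes K}$
\cite[Section 4]{BK}. As $\lambda$ has distinct parts, $\mathrm{St}$ is a summand
of $V^{\otimes K}$ for $K=(p^r-1)\binom m2$.

The map $\F_p[\Sigma_K]\to\operatorname{End}_{GL(V)}(V^{\otimes K})$ is surjective
\cite{DCP}, and idempotents lift from $\F_p[\Sigma_K]$ to
$\mathbb Z_{(p)}[\Sigma_K]$. The projection onto $\mathrm{St}$ thus comes from an
idempotent of the latter ring. Let $Y$ be the corresponding summand of
$(\Sigma^\infty_+\mathbb{CP}^{p^r})^{\otimes K}$. Its cells are even and have
dimension at most $2p^rK=p^{4r}-p^{2r}$.
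\end{proof}

We write $E_2^{s,t}(-)$ for the $E_2$-page of the Adams--Novikov spectral
sequence.

\begin{lem}\label{lem:line}
Let $W$ be a finite $(-c)$-connective spectrum with $\BP_*W$ free. Then
$E_2^{s,n+s}(Y\otimes W)=0$ whenever $sp^r>n+c$.
\end{lem}

\begin{proof}
Let $L$ be a $\PP$-comodule in degrees $\ge-c$ which is injective over $\PP_r$.
It embeds in $(\PP\,\square_{\PP_r}\F_p)\otimes L$, which has no higher $\Ext$
over $\PP$ by change of rings. The cokernel is again injective over $\PP_r$, and
it lies in degrees $\ge(2p-2)p^r-c$. By induction on $s$ we obtain
\[
\Ext^{s,t}_{\PP}(\F_p,L)=0\quad\text{for}\quad t<s(2p-2)p^r-c.
\]
This range includes $t=n+s$ when $sp^r>n+c$.

The algebraic Novikov spectral sequence \cite[Section 4.4]{Rav86} computes the
$p$-completion of the finitely generated group $E_2^{s,t}(Y\otimes W)$ from these
$\Ext$ groups, with
\[
L=(\BP_*Y/\mathfrak m)\otimes(\BP_*W/\mathfrak m)\otimes\mathfrak m^j/\mathfrak m^{j+1}.
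\]
Each such $L$ is injective over $\PP_r$ by Lemma~\ref{lem:Y}.
\end{proof}

\begin{lem}\label{lem:zero}
Let $X$ be bounded below, put $X^s=\MUb^{\otimes s}\otimes X$, and let $s\ge1$.
If $E_2^{j,n+j}(X)=0$ for all $j\ge s$, then $\pi_nX^s\to\pi_nX^{s-1}$ is zero.
\end{lem}

\begin{proof}
Let $j\ge s$ and $x\in\pi_nX^j$. The image of $x$ on the $E_1$-page is a cycle,
and hence a boundary. So after changing $x$ by an element which dies in
$\pi_nX^{j-1}$, we can lift it to $X^{j+1}$. Consequently all the groups
$\pi_nX^j$ with $j\ge s$ have the same image in $\pi_nX^{s-1}$. For large $j$
they vanish by connectivity.
\end{proof}

\begin{prop}\label{prop:curve}
Let $r\ge1$, $D=p^{4r}$ and $e=e(D)$. Then for all $n\ge0$,
\[
g(n)\le\frac{n+eD}{p^r}+e.
\]
\end{prop}

\begin{proof}
Let $Y^\vee$ be the dual of $Y$, put $Z=Y\otimes Y^\vee$, and let
$f\colon F\to\Ss$ be the fiber of the unit $\Ss\to Z$. The spectrum $F$ is
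$(-D)$-connective and $\dim F\le D$. Since $\MU\otimes Y$ is a nonzero free
$\MU$-module, a diagonal matrix entry gives a retraction of
$\MU\to\MU\otimes Z$. Hence $f$ is $\MU$-null and $\BP_*F$ is free. By
Theorem~\ref{thm:main}, the map $f^{\otimes e}$ is null.

Let $n'\le n$ and suppose that $\alpha\in\pi_{n'}\Ss$ has filtration at least
$s$, where $s>(n+eD)/p^r+e$. We claim that $\alpha$ lifts to
$\MUb^{\otimes(s-j)}\otimes F^{\otimes j}$ for $0\le j\le e$. For $j=0$ this is
the definition of the filtration.

Suppose we are given such a lift for some $j<e$. The spectrum
$F^{\otimes j}\otimes Y^\vee$ is $(-eD)$-connective and $(s-j)p^r>n+eD$. By
Lemmas~\ref{lem:line} and \ref{lem:zero}, the image of our lift in
$\MUb^{\otimes(s-j-1)}\otimes F^{\otimes j}\otimes Z$ is zero. Its image in
$\MUb^{\otimes(s-j-1)}\otimes F^{\otimes j}$ therefore lifts to
$\MUb^{\otimes(s-j-1)}\otimes F^{\otimes(j+1)}$, which proves the claim.

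Taking $j=e$, we see that $\alpha$ factors through $f^{\otimes e}$. Hence
$\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curve}]
With $D$ and $e$ as above we have $\log_pe=16r^2+O(r\log r)$, so
$eD\le p^{17r^2}$ for large $r$. Take
$r=\lfloor\sqrt{(\log_pn)/18}\rfloor$. For large $n$ we then have
$eD\le n^{17/18}\le n/p^r$, and Proposition~\ref{prop:curve} gives
$g(n)\le3n/p^r$. Since $\sqrt{18}<5$, this is at most
$n\cdot p^{-\frac15\sqrt{\log_pn}}$ once $n$ is large.
\end{proof}

\end{document}
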